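# Instanton moduli spaces of arbitrarily large dimension on a compact manifold with holonomy $G_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gutwein constructed a one-parameter family of $G_2$-instantons with structure group $SO(14)$ on a generalised Kummer construction. We show that a single generalised Kummer construction, with a single metric of holonomy $G_2$, carries families of irreducible instantons of arbitrarily large dimension, for every compact simple structure group. For $SU(2)$ the dimensions are $8k-3$, for all $k\ge1$. The families are open subsets of the full moduli space, and their members bubble along associative tori. In one example all of this persists under every small torsion-free deformation of the $G_2$-structure.

## 1. Introduction

Let $(Y,\phi)$ be a compact connected 7-manifold with a torsion-free $G_2$-structure, and let $\psi=*\phi$. A connection $A$ on a principal $G$-bundle $E\to Y$ is a *$G_2$-instanton* if $F_A\wedge\psi=0$. Let $\mathcal M(E,\phi)$ be the space of instantons modulo gauge, with the $C^\infty$ topology, and put
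$$H^1_A=\{a\in\Omega^1(\mathfrak g_E): d_A^*a=0,\ \psi\wedge d_Aa=0\}.$$
The deformation problem has index zero, so irreducible instantons are expected to be isolated.

### Known results

Instantons on compact manifolds with holonomy $G_2$ were constructed on resolutions of orbifolds by Walpuski [W1] and Platt [Pl], and on twisted connected sums in [SW, W2, MNS]. These constructions rely on rigidity or transversality hypotheses and do not produce families.

The best result on families that I know of is due to Gutwein [Gu]. On a resolution of the orbifold of [J1, II, Example 18], he uses a $\mathbb Z_2$-symmetry to construct a smooth injective curve in $\mathcal M(E,\phi)$. It is parametrised by a compact interval and consists of non-flat, infinitesimally irreducible $SO(14)$-instantons.

Bubbling of instantons along associative submanifolds is expected to occur only in codimension one in the space of $G_2$-structures [DS, W3]. Walpuski [W3] proved a gluing theorem in which $\phi$ varies with the size of the bubble, and remarked that no example of its input was known. For $\mathrm{Spin}(7)$-instantons, where the index can be positive, he constructed $(8k-3)$-dimensional families concentrated along $k$ Cayley submanifolds [W4].

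### New results

Let $G$ be a compact connected Lie group with simple Lie algebra $\mathfrak g$ and dual Coxeter number $h^\vee$. Call a homomorphism $\ell:Sp(1)\to G$ *minimal* if it is conjugate to the one given by a long root. Let $k(G)$ be the least number of minimal homomorphisms whose images generate $G$.

We have $k(G)\le\dim G$, because a non-zero adjoint orbit spans $\mathfrak g$. If $G$ is simply laced, the simple roots give $k(G)\le\operatorname{rank}G$.

**Definition.** The pair $(Y,\phi)$ has *property* $(\star)$ if it contains a four-parameter family of pairwise disjoint associative 3-tori for which the following holds. For every $G$ as above, every $k\ge k(G)$, and every union $P$ of $k$ distinct tori of the family, there are a $G$-bundle $E$ and $G_2$-instantons $A_\lambda$ on $E$, defined for all small $\lambda>0$, such that:

* **(a)** The holonomy group of $A_\lambda$ is all of $G$.
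* **(b)** $\dim H^1_{A_\lambda}=4h^\vee k-\dim G$, and a neighbourhood of $[A_\lambda]$ in $\mathcal M(E,\phi)$ is a smooth manifold of this dimension.
* **(c)** As $\lambda\to0$, $A_\lambda$ converges in $C^1_{\rm loc}(Y\setminus P)$ to a product connection, and $|F_{A_\lambda}|^2\mathrm{vol}$ converges weakly to a positive constant times the volume measure of $P$. In particular $\mathcal M(E,\phi)$ is not compact.

**Theorem 1.**

1. Joyce's simply connected generalised Kummer construction $Y_1$, with $b^2=12$ and $b^3=43$, has a torsion-free $G_2$-structure with holonomy $G_2$ and property $(\star)$.
2. There is a generalised Kummer construction $Y_2$ with holonomy $G_2$ for which $(\star)$ holds on a non-empty open subset of the 21-dimensional moduli space of torsion-free $G_2$-structures.

The $G_2$-structure does not depend on $G$, $k$ or $\lambda$. For $SU(2)$ and $SO(3)$ we obtain dimension $8k-3$ for every $k\ge1$. For Gutwein's group $SO(14)$ we obtain dimension $48k-91$ for every $k\ge7$. The formula in (b) is the same as for instantons on $S^4$ [AHS]. Our manifolds differ from the one in [Gu], about which we make no claim.

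To my knowledge, (c) is the first example of bubbling on a compact manifold with holonomy $G_2$. Part 2 shows that a generic choice of *torsion-free* $G_2$-structure need not make the moduli space compact, nor its irreducible part discrete.

Theorem 1 follows from a general criterion. Let $\phi_0$ be the flat $G_2$-structure on $\mathbb R^3\times\mathbb R^4$ written out in §2.

**Theorem 2.** Let $T^3$ be a flat torus, let $R>0$, and let $U=T^3\times\overline{B^4_R}$. There is $\epsilon>0$ such that $(Y,\phi)$ has property $(\star)$ whenever:

* $b^1(Y)=0$, and $Y$ has an involution $\sigma$ with $\sigma^*\phi=-\phi$;
* $U$ embeds in $Y$ so that $\sigma(p,x)=(-p,x)$ on $U$ and $\|\phi-\phi_0\|_{C^5(U)}<\epsilon$.

### Method and credit

We graft charge-one instantons onto the product connection, transversally to $k$ tori, as Taubes did at points in dimension four [Ta]. The scale and framing along each torus must come from a harmonic spinor; this is the Fueter condition of [DS, W3]. The involution forces the tori and the spinors to exist, and it removes the obstruction to gluing.

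The idea of removing obstructions by a symmetry comes from [DPW] and [Gu]. The splitting of the linear problem into a fibrewise kernel and its complement, with differently weighted norms, follows [W3, W4]; see also [Br]. Those gluing theorems do not apply here, since our tori are obstructed and our background connection is reducible. We therefore prove all the estimates we need.

Throughout, $\alpha=1/10$. It serves both as Hölder exponent and as weight. Indices range over $i\in\{1,2,3\}$, $b\in\{4,\dots,7\}$ and $m\in\{1,\dots,7\}$.

## 2. Preliminaries

### 2.1 Linear algebra

Write $\mathbb R^7=\operatorname{Im}\mathbb H\oplus\mathbb H$, with imaginary units $\mathbf i_1,\mathbf i_2,\mathbf i_3$ and $x=x_4+x_5\mathbf i_1+x_6\mathbf i_2+x_7\mathbf i_3$. Put
$$\omega_1=dx_{45}+dx_{67},\qquad \omega_2=dx_{46}-dx_{57},\qquad \omega_3=dx_{47}+dx_{56},$$
$$\phi_0=dx_{123}-\sum_i dx_i\wedge\omega_i,\qquad \psi_0=dx_{4567}-dx_{23}\wedge\omega_1-dx_{31}\wedge\omega_2-dx_{12}\wedge\omega_3 .$$
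A *$G_2$-frame* is a frame in which $\phi$ equals $\phi_0$. Since $dx\wedge d\bar x=-2\sum\omega_i\mathbf i_i$, the map $(u,x)\mapsto(qu\bar q,qx)$ lies in $G_2$ for every unit quaternion $q$.

The form $d\bar x\wedge dx$ is anti-self-dual, and direct computation gives $d\bar x\wedge\omega_i=-(*_4d\bar x)\mathbf i_i$. Hence, for $\eta_i\in\mathbb H$,
$$d\bar x\wedge dx\wedge\psi_0=0,\qquad d\bar x\wedge\Big(\sum_i\eta_i\,dx_i\Big)\wedge\psi_0=-dx_{123}\wedge(*_4d\bar x)\sum_i\mathbf i_i\eta_i. \tag{1}$$

On $S=\mathbb R\oplus\mathbb R^7$ define
$$\gamma_m(\xi,a)=\big(-a_m,\ \xi\,dx_m+*(\psi_0\wedge dx_m\wedge a)\big).$$
This is octonion multiplication, so the $\gamma_m$ are skew, anticommute, and square to $-1$. Split $S=S_0\oplus S_1$, where $S_0=\mathbb R\oplus\operatorname{Im}\mathbb H$ and $S_1=\mathbb H$. The $\gamma_i$ preserve these summands and the $\gamma_b$ exchange them.

An anti-self-dual form $F$ on $\mathbb H$ acts as zero on $S_0$ by Clifford multiplication. Indeed, it sends $(1,0)$ to $(0,*(\psi_0\wedge F))=0$, and it commutes with the $\gamma_i$.

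### 2.2 The equation

For a connection $A$ and $v=(\xi,a)\in(\Omega^0\oplus\Omega^1)(\mathfrak g_E)$, set
$$\Psi_A(v)=\big(d_A^*a,\ d_{A+a}\xi+*(F_{A+a}\wedge\psi)\big)=\Psi_A(0)+L_Av+Q(v,v).$$
Here $Q(v,v')=(0,[a,\xi']+\frac12*([a\wedge a']\wedge\psi))$. In a $G_2$-frame, $L_A=\sum\gamma_m\nabla^A_m$. It is a twisted Dirac operator, hence elliptic and self-adjoint. We use three standard facts.

**(F1)** If the second component of $\Psi_A(v)$ vanishes, then $d_{A+a}\xi=0$ and $A+a$ is an instanton. To see this, apply $d^*_{A+a}$, use the Bianchi identity, and integrate against $\xi$. In the same way, if $A$ is an instanton and $L_A(\xi,a)=0$, then $d_A\xi=0$.

**(F2)** For the product connection, $L^2=\nabla^*\nabla$ by the Lichnerowicz formula. So if $b^1(Y)=0$, the kernel of $L$ consists of the constants $(\xi,0)$.

**(F3)** An involution with $\sigma^*\phi=-\phi$ is an orientation-reversing isometry that preserves $\psi$. Suppose it lifts to an involution of $E$ preserving $A$, and put $\tau(\xi,a)=(-\sigma^*\xi,\sigma^*a)$. Then $\Psi_A\circ\tau=-\tau\circ\Psi_A$ and $L_A\tau=-\tau L_A$.

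We also use two elementary observations.

**(R)** Suppose $v$ solves a first-order linear elliptic equation with smooth data away from a submanifold of codimension four, and $|v|=o(\mathrm{dist}^{-3})$. Cutting off test functions near the submanifold shows that $v$ is a weak solution across it. Hence $v$ is smooth.

**(M)** A non-negative subharmonic function on $\mathbb R^3\times\mathbb R^4$ that is bounded by $C|z|^{-2-2\alpha}$, with $z\in\mathbb R^4$, vanishes. Indeed, its means over large balls tend to zero.

### 2.3 The model on $\mathbb R^4$

The standard instanton on $\mathbb H$ and its curvature are
$$I=\frac{\operatorname{Im}(\bar z\,dz)}{1+|z|^2},\qquad F_I=\frac{d\bar z\wedge dz}{(1+|z|^2)^2}.$$
Fix a minimal $\ell$ and use it to regard $I$ as a $G$-connection. Under $\ell$ there is the standard decomposition
$$\mathfrak g_{\mathbb C}=\operatorname{Sym}^2\mathbb C^2\ \oplus\ (\mathbb C^2)^{\oplus(2h^\vee-4)}\ \oplus\ (\text{trivial}). \tag{2}$$
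Let $D=\sum_b\gamma_b\nabla^I_b$, acting on $S\otimes\mathfrak g$-valued functions. Let $K$ be the space of solutions of $D\kappa=0$ that tend to zero at infinity.

**Lemma 3.**

1. Every $\kappa\in K$ takes values in $S_1\otimes\mathfrak g$ and satisfies $|\partial^l\kappa|\le C_l(1+|z|)^{-3-l}$ for all $l\ge0$. Moreover $\gamma_iK=K$ and $\dim K=4h^\vee$.
2. Suppose that $(\sum\gamma_i\partial_i+D)v=0$ on $\mathbb R^3\times\mathbb R^4$ and $|v|\le C(1+|z|)^{-1-\alpha}$. Then $v(p,\cdot)\in K$ for every $p\in\mathbb R^3$.

*Proof.* (1) Since $F_I$ is anti-self-dual, $D^2=\nabla^*\nabla$ on $S_0\otimes\mathfrak g$. By the maximum principle, the $S_0$-component of $\kappa$ vanishes. The $\gamma_i$ anticommute with $D$, so they preserve $K$.

The Clifford module $S\otimes\mathbb C$ is two copies of the spinor module of $\mathbb R^4$, with chiral halves $S_0\otimes\mathbb C$ and $S_1\otimes\mathbb C$. The connection $I$ extends to $S^4$. By conformal covariance, $\kappa$ corresponds to a pair of harmonic spinors on $S^4\setminus\{\infty\}$, of norm comparable to $(1+|z|)^3|\kappa|$. These extend smoothly by (R). Hence $\kappa=O(|z|^{-3})$, and rescaled interior estimates bound its derivatives.

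Conversely, harmonic spinors on $S^4$ give decaying solutions on $\mathbb R^4$. They all have the same chirality, so the index theorem counts them. The three kinds of summand in (2) contribute $4$, $1$ and $0$ each. Thus $\dim K=2(4+2h^\vee-4)=4h^\vee$.

(2) The square of the operator is $-\sum\partial_i^2+D^2$. So the $S_0$-component of $v$ has subharmonic squared norm, and it vanishes by (M). The $S_0$-component of the equation now reads $Dv=0$. ∎

## 3. Associative tori

In §§3–6 we assume the hypotheses of Theorem 2. We identify graphs over $T^3$ with $T^3$. "Even" and "odd" refer to $p\mapsto-p$, and means are taken with respect to the flat measure.

Let $P$ be an associative graph, and let $e_1,\dots,e_7$ be a $G_2$-frame along $P$ with $e_1,e_2,e_3$ tangent. The frame identifies the normal bundle with $P\times\mathbb H$, and the normal connection takes the form
$$\nabla^\perp x=dx+\mu x-x\nu,\qquad \mu,\nu\in\Omega^1(P,\operatorname{Im}\mathbb H).$$
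Given a positive function $f$ on $P$, put $\eta=d\log f+\mu$. Write $\eta_i=\eta(e_i)$ and $\nu_i=\nu(e_i)$. Let $\varpi_i\in\mathfrak{so}(7)\subset\operatorname{End}S$ be the Levi-Civita connection matrix of the frame, evaluated on $e_i$.

**Lemma 4.** For small $\epsilon$ there are pairwise disjoint associative tori $P_c\subset U$, for $c\in\mathbb R^4$ with $|c|<\epsilon$, which are graphs of even maps. Each carries a smooth frame as above and a smooth even function $f>0$ such that
$$\sigma_*e_i=-e_i,\qquad\sigma_*e_b=e_b,\qquad \sum_i\mathbf i_i\eta_i=0. \tag{3}$$
As $\epsilon\to0$, we have $e_i\to\partial_i$ and $\eta_i,\nu_i,\varpi_i\to0$ in $C^{0,\alpha}(T^3)$, uniformly in $\phi$ and $c$.

*Proof.* The operator $D_0=\sum\mathbf i_i\partial_i$ on $\mathbb H$-valued functions on $T^3$ squares to the Laplacian. It is therefore an isomorphism from even $C^{l+1,\alpha}$ functions of mean zero onto odd $C^{l,\alpha}$ functions.

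*The tori.* The graph of a $C^1$-small map $u:T^3\to\mathbb H$ is associative if and only if
$$\mathcal F(\phi,u):=\big(\psi(\partial_b,\ \partial_1+\partial_1u,\ \partial_2+\partial_2u,\ \partial_3+\partial_3u)\big)_{b=4,\dots,7}$$
vanishes along it. The map $\mathcal F:C^5\times C^{2,\alpha}\to C^{1,\alpha}$ is $C^1$ near $(\phi_0,0)$, and its $u$-derivative there is $D_0$. If $\sigma^*\phi=-\phi$ and $u$ is even, then $\mathcal F(\phi,u)$ is odd.

The implicit function theorem gives even solutions $u_c=c+u'(\phi,c)$, where $u'$ has mean zero, is $C^1$ in $(\phi,c)$, and satisfies $u'(\phi_0,c)=0$. They are smooth by elliptic regularity. For small $\epsilon$ we have $\|\partial_cu'\|\le\frac12$. Thus $|u_c-u_{c'}|\ge\frac12|c-c'|$ everywhere, and the graphs are disjoint.

*A first frame.* Obtain $e_1,e_2$ by orthonormalising the first two coordinate tangent vectors of the graph. Let $e_4$ be the normalised normal component of $\partial_4$. Put $e_3=e_1\times e_2$ and $e_{4+i}=e_4\times e_i$. This is a $G_2$-frame, $C^{1,\alpha}$-close to the standard one. It has the parities in (3), because $\sigma$ reverses the sign of the cross product. It follows that $\sigma^*\mu=\mu$ and $\sigma^*\nu=\nu$.

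*The spinor.* The operator $q\mapsto\sum\mathbf i_i(dq+\mu q)(e_i)$ sends even functions to odd ones and is close to $D_0$. So its kernel contains an even function $q$ of mean $1$ that is $C^{1,\alpha}$-close to $1$. This $q$ is smooth and nowhere zero.

Write $q=f\hat q$ with $f=|q|$, and rotate the frame by the element $(u,x)\mapsto(\hat qu\hat q^{-1},\hat qx)$ of $G_2$. This preserves the parities and replaces $\mu$ by $\hat q^{-1}d\hat q+\hat q^{-1}\mu\hat q$. In the new frame $(e'_m)$ we therefore have $\eta=q^{-1}(dq+\mu q)$. The equation for $q$ may be written using any orthonormal basis of $\operatorname{Im}\mathbb H$, so
$$0=\sum_i\hat q\,\mathbf i_i\hat q^{-1}\,(dq+\mu q)(e_i')=q\sum_i\mathbf i_i\,\eta(e'_i).$$
Thus the new frame satisfies (3). The convergence statement holds because $u_c\to0$ in $C^{2,\alpha}$ and $q\to1$ in $C^{1,\alpha}$. ∎

Let $P$ be one of these tori. Regard a map $s:P\to K$ as a function of $(p,z)\in P\times\mathbb H$, and define
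$$\mathcal Ts=\sum_i\gamma_i\Big(e_i+\varpi_i+\frac{\operatorname{ad}\nu_i}{1+|z|^2}-\nabla^I_{\eta_iz-z\nu_i}\Big)s,\qquad \mathcal Ds=\operatorname{pr}_K(\mathcal Ts).$$
Here $e_i$ differentiates in $p$, and $\operatorname{pr}_K$ is the $L^2(\mathbb R^4)$-projection onto $K$. It is defined because $\mathcal Ts=O(|z|^{-3})$.

**Lemma 5.** If $\epsilon$ is small enough, independently of $G$ and $\ell$, then
$$\|s\|_{C^{1,\alpha}}+|w|\le C\|\mathcal Ds+w\|_{C^{0,\alpha}}$$
for all $s:P\to K$ of mean zero and all $w\in K$.

*Proof.* We have $\mathcal D=\sum\gamma_ie_i+B$, where $B(p)\in\operatorname{End}K$ is a fixed linear function of $\eta_i(p),\nu_i(p),\varpi_i(p)$. The estimate holds for $\sum\gamma_i\partial_i$, whose square is the Laplacian. By Lemma 4 it holds for $\mathcal D$ when $\epsilon$ is small.

Both $D$ and $\mathcal T$ respect the decomposition (2). So the complexification of $\mathcal D$ is a direct sum of copies of two operators, belonging to $\operatorname{Sym}^2\mathbb C^2$ and $\mathbb C^2$. These do not depend on $G$ or $\ell$, so one $\epsilon$ works in all cases. ∎

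This fixes $\epsilon$.

## 4. Approximate instantons

Fix $G$, an integer $k\ge k(G)$, and a union $P=P_1\sqcup\dots\sqcup P_k$ of tori from Lemma 4. Fix minimal homomorphisms $\ell_1,\dots,\ell_k$ whose images generate $G$. Near $P_j$ we always map $Sp(1)$ to $G$ by $\ell_j$, and $K$ means the corresponding space $K_j$.

From now on $\lambda>0$ is small. Constants, including those implicit in $\lesssim$ and $O(\cdot)$, are independent of $\lambda$.

### 4.1 Coordinates

Use the coordinates $(p,y)\mapsto\exp_p(f(p)y)$, $y\in\mathbb H$, on disjoint tubes $r:=|y|<5r_0$ around the $P_j$. In these coordinates $\sigma(p,y)=(-p,y)$. Extend the frame by parallel transport along normal geodesics. The result is a $G_2$-frame $\hat e_m$, since $\phi$ is parallel. We write tensors on the tubes in this frame.

The symbols $e_i$ and $\partial_b$ now denote the product vector fields on $P\times\mathbb H$. We write $O(r^l)$ for a smooth, $\lambda$-independent quantity vanishing to order $l$ along $P$. Put
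$$\beta=dy-y\nu,\qquad\theta=\beta+\eta y=f^{-1}\nabla^\perp(fy).$$

Let $X$ be a tangent vector at $(p,y)$, with projection $X_P$ to $TP$. Its image in $TY$ is $J(1)$, where $J$ is the Jacobi field along the normal geodesic with
$$J(0)=X_P,\qquad J'(0)=f\theta(X)-\mathrm{Sh}_{fy}X_P.$$
Here $\mathrm{Sh}$ is the shape operator, which takes values in $TP$. Since $J''=O(r^2)J$, the normal part of the dual coframe is
$$\hat e^4+\hat e^5\mathbf i_1+\hat e^6\mathbf i_2+\hat e^7\mathbf i_3=f\theta+O(r^2), \tag{4}$$
and $\hat e^i=e^i+\sum_{i'}O(r)e^{i'}+O(r^2)$. Dually,
$$\hat e_i\equiv e_i-\partial_{\eta_iy-y\nu_i},\qquad \hat e_b\equiv f^{-1}\partial_b, \tag{5}$$
modulo vector fields of the form $\sum O(r)e_i+\sum O(r^2)\partial_b$.

### 4.2 Norms

Extend $r$ to a $\sigma$-invariant function that is smooth and positive on $Y\setminus P$ and at least $5r_0$ outside the tubes. Put
$$\rho=(r^2+\lambda^2)^{1/2},\qquad W=\lambda^\alpha\rho^{-1-\alpha}.$$
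Let $B_x$ be the ball of radius $c_0\rho(x)$ about $x$. The constant $c_0$ is chosen so small that $B_x$ is geodesically convex and $\rho$ varies by a factor of at most $2$ on it.

For $l\in\{0,1\}$, using fixed $\sigma$-invariant connections, define
$$|v|_l(x)=\sum_{l'\le l}\rho(x)^{l'}\sup_{B_x}|\nabla^{l'}v|+\rho(x)^{l+\alpha}[\nabla^lv]_{\alpha,B_x}.$$
We write $v=O_l(h)$ if $|v|_l\lesssim h$. Our two norms are
$$\|v\|_1=\sup\frac{|v|_1}{W},\qquad\|g\|_0=\sup\frac{\rho\,|g|_0}{W}.$$

### 4.3 The connection

Define $E$ by gluing the trivial $G$-bundles on $Y\setminus P$ (the *outer* trivialisation) and on the tubes (the *inner* trivialisation), with transition function $\ell_j(y/|y|)$. The convention is that the outer product connection has inner connection form $\Theta=\operatorname{Im}(\bar y\,dy)/r^2$. Lift $\sigma$ to $E$ trivially in both trivialisations.

Let $\chi=\chi(r)$ be a cut-off function equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$. Define $\tilde A_\lambda$ to be the product connection outside the tubes, and in the inner trivialisation set
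$$\tilde A_\lambda=\Theta+\chi(r/2)\,\frac{\lambda^2}{\rho^2}\,(\nu-\Theta).$$
For $r\le2r_0$ this equals
$$\frac{\operatorname{Im}(\bar y\,dy)+\lambda^2\nu}{\rho^2}=\nu+\frac{\operatorname{Im}(\bar y\beta)}{\rho^2}. \tag{6}$$
So $\tilde A_\lambda$ is smooth and $\sigma$-invariant. In the inner trivialisation its $l$-th derivatives are $O(\rho^{-1-l})$. In the outer trivialisation its $l$-th derivatives are $O(\lambda^2r^{-3-l})$.

**Lemma 6.** The error $\mathcal E=\Psi_{\tilde A_\lambda}(0)$ satisfies $\|\mathcal E\|_0\lesssim\lambda^{2-\alpha}$.

*Proof.* It suffices to show that $F_{\tilde A_\lambda}\wedge\psi=O_0(\lambda^2\rho^{-2})$. This is clear for $r\ge r_0$. For $r\le2r_0$ we claim that
$$F_{\tilde A_\lambda}=\frac{\lambda^2}{\rho^4}\,\bar\beta\wedge\beta+\frac{\lambda^2}{\rho^2}\,(d\nu+\nu\wedge\nu). \tag{7}$$
For $h:P\to Sp(1)$, the substitution $(y,\nu)\mapsto(yh,\ h^{-1}\nu h+h^{-1}dh)$ sends $\beta$ to $\beta h$. It therefore acts on (6) as a gauge transformation and conjugates both sides of (7). So we may assume that $\nu$ vanishes at the point of $P$ under consideration. Then (7) follows from the formula for $F_I$.

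Next,
$$\bar\beta\wedge\beta=\bar\theta\wedge\theta-(\bar\theta\wedge\eta)\,y-\bar y\,(\bar\eta\wedge\theta)+O(r^2).$$
By (1), (3) and (4), we have $\bar\theta\wedge\theta\wedge\psi=O(r^2)$ and $\bar\theta\wedge\eta\wedge\psi=O(r)$. Conjugating the latter gives $\bar\eta\wedge\theta\wedge\psi=O(r)$. Hence $\bar\beta\wedge\beta\wedge\psi=O(r^2)$, and (7) gives the bound. ∎

Write $L=L_{\tilde A_\lambda}$. By (5) and (6), on $r\le2r_0$ we have
$$L=f^{-1}D_\lambda+\mathcal T_\lambda+\mathcal R,\qquad \mathcal R=\sum O(r)\nabla_{e_i}+\sum O(r^2)\nabla_{\partial_b}+O(r). \tag{8}$$
Here $D_\lambda$ and $\mathcal T_\lambda$ are the operators $\lambda^{-1}D$ and $\mathcal T$ in the variable $z=y/\lambda$, and $\nabla=d+\operatorname{ad}\tilde A_\lambda$. We have used that, along $P$, the Levi-Civita connection matrix of $\hat e_m$ vanishes on normal vectors.

## 5. Linear estimates

### 5.1 The fibrewise kernel

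For $s:P\to K$ put
$$\hat s(p,y)=\lambda^{-1}s(p,y/\lambda),\qquad \iota s=\chi\hat s.$$
For a section $g$ supported in $r\le2r_0$, define $\pi_0g:P\to K$ by
$$\pi_0g(p)=\operatorname{pr}_K\big(z\mapsto\lambda\, g(p,\lambda z)\big).$$
Then $\pi_0(\chi\iota s)=M_\lambda s$, where $M_\lambda=1+O(\lambda^2)$ is a constant endomorphism of $K$ on each $P_j$. Define $\pi g=M_\lambda^{-1}\pi_0(\chi g)$, so that $\pi\iota=1$. Hölder norms on $P$ are the ordinary unweighted ones.

**Lemma 7.**

1. If $g=O_0(W)$, then $\|\pi g\|_{C^{0,\alpha}}\lesssim\lambda^{-\alpha}$, and likewise for $\pi_0$. In particular $\|\pi g\|_{C^{0,\alpha}}\lesssim\lambda^{-1-\alpha}\|g\|_0$ for every $g$.
2. $\|\iota s\|_1\lesssim\|s\|_{C^{1,\alpha}}$ and $\|\iota s\|_0+\|L\iota s\|_0\lesssim\lambda\|s\|_{C^{1,\alpha}}$.
3. $\|\pi L\iota s-\mathcal Ds\|_{C^{0,\alpha}}\lesssim\lambda^{1-\alpha}\|s\|_{C^{1,\alpha}}$.
4. If $\pi v=0$, then $\|\pi Lv\|_{C^{0,\alpha}}\lesssim\lambda^{-\alpha}\|v\|_1$.

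*Proof.* (1) We have $|\lambda g(p,\lambda z)|\lesssim(1+|z|)^{-1-\alpha}$, which is integrable against $(1+|z|)^{-3}$. Also, for all $p,p'\in P_j$,
$$|g(p,y)-g(p',y)|\lesssim W\rho^{-\alpha}d(p,p')^\alpha\le W\lambda^{-\alpha}d(p,p')^\alpha .$$
This proves the first claim. The second follows from $\rho\ge\lambda$.

(2) Let $\|s\|_{C^{1,\alpha}}=1$. By Lemma 3, $\hat s=O_1(\lambda^2\rho^{-3})$ and $e_i\hat s=O_0(\lambda^2\rho^{-3})$. Since $D_\lambda\hat s=0$, equation (8) gives
$$L\iota s=\chi\mathcal T_\lambda\hat s+O_0(\lambda^2\rho^{-2}),\qquad \mathcal T_\lambda\hat s=O_0(\lambda^2\rho^{-3}). \tag{9}$$
The term involving $d\chi$ is $O_0(\lambda^2)$ and is included in the remainder. Now use $\lambda^2\rho^{-3}\le\lambda W/\rho\le W$.

(3) The remainder in (9) is $O_0(\lambda W)$, so by (1) it contributes $O(\lambda^{1-\alpha})$. The main term contributes
$$M_\lambda^{-1}\operatorname{pr}_K\big(\chi(\lambda|z|)^2\,\mathcal Ts\big).$$
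This differs from $\mathcal Ds$ by $O(\lambda^2)$ in $C^{0,\alpha}$, because $\int_{|z|>r_0/\lambda}|z|^{-6}=O(\lambda^2)$.

(4) Let $\|v\|_1=1$. Both $(\mathcal T_\lambda-\sum\gamma_ie_i)v$ and $\mathcal Rv$ are $O_0(W)$, since every derivative in these operators has a coefficient $O(r)$. Hence
$$\chi Lv=f^{-1}D_\lambda(\chi v)+\sum_i\gamma_ie_i(\chi v)+O_0(W).$$
The map $\pi_0$ kills the first term, by integration by parts in the fibre. The $\gamma_i$ are skew and preserve $K$, so $\pi_0$ sends the second term to $\sum\gamma_ie_i\pi_0(\chi v)=0$. Apply (1) to the remainder. ∎

### 5.2 The complement

Fix a smooth $\sigma$-invariant function $\zeta$, supported outside the tubes, with $\int_Y\zeta=1$. In the outer trivialisation define
$$\jmath n=(\lambda^\alpha\zeta n,\,0)\quad\text{for }n\in\mathfrak g,\qquad c_-(\xi,a)=\int_Y\zeta\xi\in\mathfrak g.$$

**Lemma 8.** If $\pi v=0$ and $c_-(v)=0$, then $\|v\|_1+|n|\lesssim\|Lv+\jmath n\|_0$ for all $n\in\mathfrak g$.

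*Proof.* Schauder estimates on the rescaled balls $B_x$ give $\|v\|_1\lesssim\|Lv\|_0+\sup|v|/W$. Also $\|\jmath n\|_0\lesssim|n|$. So if the lemma fails, there is a sequence $\lambda\to0$, with $v$ and $n$ satisfying the hypotheses, such that
$$\sup|v|/W+|n|=1,\qquad\|v\|_1\lesssim1,\qquad\|Lv+\jmath n\|_0\to0 .$$
We pass to subsequences freely. All limits below exist in $C^1_{\rm loc}$ by the Arzelà–Ascoli theorem.

*Away from $P$.* In the outer trivialisation, $\lambda^{-\alpha}v\to v_\infty$ on $Y\setminus P$ and $n\to n_\infty$. The limit satisfies $|v_\infty|\le r^{-1-\alpha}$ and $L_0v_\infty+(\zeta n_\infty,0)=0$, where $L_0$ belongs to the product connection. By (R) this equation holds on all of $Y$. Pairing it with constants gives $n_\infty=0$. Then (F2) and $c_-(v_\infty)=0$ give $v_\infty=0$.

Consequently there are points $x_\lambda$ with $|v(x_\lambda)|\ge\frac12W(x_\lambda)$, and they satisfy $\rho(x_\lambda)\to0$. We rescale about their foot points on $P$. There are two cases.

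*Case 1: $\rho(x_\lambda)/\lambda\to\infty$.* Rescale lengths by $\rho(x_\lambda)^{-1}$, divide $v$ by $W(x_\lambda)$, and use the outer trivialisation. The rescaled connection forms tend to zero away from $P$. The limit is a non-zero solution of the flat Dirac equation on $\mathbb R^3\times(\mathbb R^4\setminus0)$, bounded by $C|z|^{-1-\alpha}$. By (R) it is smooth and harmonic on $\mathbb R^7$. By (M) it vanishes, a contradiction.

*Case 2: $\rho(x_\lambda)/\lambda$ is bounded.* Rescale lengths by $\lambda^{-1}$, multiply $v$ by $\lambda$, and use the inner trivialisation. By (8), after a linear change of coordinates on $\mathbb R^3$, the limit $v_\infty$ is a non-zero solution as in Lemma 3(2). So $v_\infty(p,\cdot)\in K$ for all $p$. On the other hand, $\pi v=0$ and dominated convergence show that $v_\infty(p,\cdot)$ is orthogonal to $K$. Hence $v_\infty=0$, a contradiction. ∎

### 5.3 An invertible operator

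Let $V$ and $Z$ be the spaces of $C^{1,\alpha}$ and $C^{0,\alpha}$ sections of $(\Lambda^0\oplus\Lambda^1)\otimes\mathfrak g_E$. Let $\mathbb K=\bigoplus_jK_j$, regarded as the space of locally constant maps $P\to K$. It has dimension $4h^\vee k$.

Let $c_+(v)\in\mathbb K$ be the collection of means of $\pi v$ over the $P_j$. The map $(c_+,c_-):V\to\mathbb K\oplus\mathfrak g$ is onto, as one sees from the sections $\iota w$ and $\jmath n$. Let $V^0$ be its kernel. Define
$$\mathbb L:X=V^0\oplus\mathbb K\oplus\mathfrak g\to Z,\qquad\mathbb L(v,w,n)=Lv+\iota w+\jmath n .$$
With $v^\perp=v-\iota\pi v$, use the norms
$$\|(v,w,n)\|_X=\|\pi v\|_{C^{1,\alpha}}+|w|+\lambda^{-1/2}\big(\|v^\perp\|_1+|n|\big),$$
$$\|g\|_Z=\|\pi g\|_{C^{0,\alpha}}+\lambda^{-1/2}\|g\|_0 .$$
We abbreviate $\|(v,0,0)\|_X$ to $\|v\|_X$. Lemma 7(2) gives $\|v\|_1\lesssim\|v\|_X$.

**Proposition 9.** For small $\lambda$, the operator $\mathbb L$ is invertible and $\|\mathbb L^{-1}\|\lesssim1$.

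*Proof.* Let $g=\mathbb L(v,w,n)$ and $s=\pi v$. Put $N_1=\|s\|_{C^{1,\alpha}}+|w|$ and $N_2=\|v^\perp\|_1+|n|$.

We have $Lv^\perp+\jmath n=g-L\iota s-\iota w$. Lemmas 8 and 7(2) give
$$N_2\lesssim\|g\|_0+\lambda N_1 .$$
We also have $\pi L\iota s+w=\pi g-\pi Lv^\perp$, and $s$ has mean zero on each $P_j$. Lemmas 5, 7(3) and 7(4) give
$$N_1\lesssim\|\pi g\|_{C^{0,\alpha}}+\lambda^{1-\alpha}N_1+\lambda^{-\alpha}N_2 .$$
Together these imply
$$N_1+\lambda^{-1/2}N_2\lesssim\|g\|_Z+\lambda^{1/2-\alpha}\big(N_1+\lambda^{-1/2}N_2\big),$$
and the last term can be absorbed. So $\mathbb L$ is injective, with the stated bound.

Finally, $L:V\to Z$ has index zero and $V^0$ has codimension $\dim(\mathbb K\oplus\mathfrak g)$. Hence $\mathbb L$ has index zero and is onto. ∎

For $v=(\xi,a)$ put $Q'(v,v')=\sum_m\gamma_m[a_m,v']$, so that $L_{\tilde A_\lambda+a}=L+Q'(v,\cdot)$.

**Lemma 10.** For $v,v'\in V^0$,
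$$\|Q(v,v')\|_Z+\|Q'(v,v')\|_Z\lesssim\lambda^{-3/5}\|v\|_X\|v'\|_X.$$

*Proof.* The argument is the same for $Q$ and $Q'$. Both have constant coefficients in $G_2$-frames, and $\rho W\le1$. Therefore $\|Q(v,v')\|_0\lesssim\|v\|_1\|v'\|_1$, which bounds the second term of the $Z$-norm.

Both maps send a pair of $S_1\otimes\mathfrak g$-valued sections to an $S_0\otimes\mathfrak g$-valued section, and $\pi$ annihilates such sections. Hence $\pi Q(\iota\pi v,\iota\pi v')=0$.

Each remaining term of $Q(v,v')$ contains $v^\perp$ or $v'^\perp$, so its $\|\cdot\|_0$-norm is $O(\lambda^{1/2})\|v\|_X\|v'\|_X$. By Lemma 7(1), its projection is $O(\lambda^{-1/2-\alpha})\|v\|_X\|v'\|_X$, and $\frac12+\alpha=\frac35$. ∎

## 6. Proof of Theorem 2

### Existence

We first solve
$$\Psi_{\tilde A_\lambda}(v)+\iota w+\jmath n=0,\qquad(v,w,n)\in X. \tag{10}$$
This is the fixed point equation $(v,w,n)=-\mathbb L^{-1}(\mathcal E+Q(v,v))$. Lemmas 6 and 7(1) give
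$$\|\mathcal E\|_Z\lesssim\lambda^{1-2\alpha}=\lambda^{4/5}.$$
By Proposition 9 and Lemma 10, for a suitable constant $C_1$ and small $\lambda$, the fixed point map preserves the ball of radius $C_1\lambda^{4/5}$ in $X$. Its Lipschitz constant there is $O(\lambda^{1/5})$. So (10) has exactly one solution in this ball. The section $v=(\xi,a)$ is smooth by elliptic regularity.

Now we use the symmetry. On the tubes, $\tau$ is pull-back by $p\mapsto-p$, followed by $-1$ on $S_0$ and $+1$ on $S_1$. Therefore
$$\tau\iota s=\iota(s\circ\sigma),\qquad\pi\tau v=(\pi v)\circ\sigma,\qquad\tau\jmath n=-\jmath n,\qquad c_\pm\circ\tau=\pm c_\pm . \tag{11}$$
In particular $(v,w,n)\mapsto(\tau v,-w,n)$ is an isometric involution of $X$. Applying $-\tau$ to (10) and using (F3), we see that it maps solutions to solutions. By uniqueness, $\tau v=v$ and $w=0$.

The term $\jmath n$ affects only the first component of (10). By (F1), $A_\lambda:=\tilde A_\lambda+a$ is therefore a $\sigma$-invariant $G_2$-instanton. From $\|v\|_1\lesssim\lambda^{4/5}$ we get
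$$a=O_1(\lambda^{4/5}W),\qquad|F_{A_\lambda}-F_{\tilde A_\lambda}|\lesssim\lambda^{4/5}W/\rho. \tag{12}$$

### Proof of (a)

Fix a base point outside the tubes, and points $p_j\in P_j$. Join the base point to $p_j$ by a path that stays in $r\ge4r_0$ until it reaches the ray $\{p_j\}\times\mathbb R_{\ge0}$, and then follows this ray.

On the ray the two trivialisations agree, and the connection form of $\tilde A_\lambda$ vanishes along the whole path. The integral of $W$ along the path is bounded independently of $\lambda$. So, by (12), the parallel transport of $A_\lambda$ along the path tends to $1\in G$.

By (7) and (12), $\lambda^2F_{A_\lambda}$ restricted to the normal space at $p_j$ tends to $\ell_j(d\bar y\wedge dy)$. The values of this form span $\ell_j(\mathfrak{sp}(1))$. By the Ambrose–Singer theorem, the holonomy algebra of $A_\lambda$ contains elements converging to a basis of each $\ell_j(\mathfrak{sp}(1))$.

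These bases together generate $\mathfrak g$, and generating $\mathfrak g$ is an open condition on a finite tuple. Thus for small $\lambda$ the holonomy algebra is $\mathfrak g$, and the holonomy group is $G$.

### Proof of (b)

Write $A=A_\lambda$. Use subscripts $\pm$ for the eigenspaces of $\tau$ in $V$, $V^0$ and $Z$. By Lemma 10, the operator
$$\mathbb L_A(v',w,n)=L_Av'+\iota w+\jmath n$$
differs from $\mathbb L$ by $O(\lambda^{1/5})$ in norm. So $\mathbb L_A:X\to Z$ is an isomorphism. By (a) and (F1), every element of $\ker L_A$ has zero $\Omega^0$-component. Thus $\ker L_A=H^1_A$.

*There is no odd kernel.* Let $v'\in\ker L_A\cap V_-$. Then $c_-(v')=0$, because the $\Omega^0$-component vanishes, and $c_+(v')=0$ by (11). So $v'\in V^0$ and $\mathbb L_A(v',0,0)=0$, which forces $v'=0$. Therefore $\tau=1$ on $H^1_A$. By self-adjointness, $L_A:V_+\to Z_-$ is onto.

*The dimension.* By (F3) and (11), $\mathbb L_A$ intertwines $(v',w,n)\mapsto(\tau v',-w,n)$ with $-\tau$. So it restricts to an isomorphism $V^0_+\oplus\mathfrak g\to Z_-$. Hence $L_A:V_+^0\to Z_-$ has index $-\dim G$.

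On $V_+$ the map $c_-$ vanishes and $c_+$ is onto. So $V^0_+$ has codimension $4h^\vee k$ in $V_+$. It follows that
$$\dim H^1_A=\operatorname{ind}(L_A:V_+\to Z_-)=4h^\vee k-\dim G .$$

*Smoothness.* Let $\Pi$ be the $L^2$-projection onto $\ker L_A$. By the implicit function theorem, for each small $\kappa\in H^1_A$ there is a unique small $v(\kappa)\in V$ with
$$\Pi v(\kappa)=\kappa,\qquad(1-\Pi)\Psi_A(v(\kappa))=0.$$
By elliptic regularity, $v(\kappa)$ is smooth and depends smoothly on $\kappa$ in every Hölder norm.

Since $\tau\kappa=\kappa$, uniqueness gives $\tau v(\kappa)=v(\kappa)$. Then $\Psi_A(v(\kappa))$ is a $\tau$-odd element of $\ker L_A$, so it is zero. Hence the small zeros of $\Psi_A$, invariant or not, are exactly the $v(\kappa)$.

For connections $A'$ near $A$, the operator $d_{A'}$ is injective on $\Omega^0(\mathfrak g_E)$. So, by (F1), these zeros are precisely the pairs $(0,a')$ with $a'$ small, $d_A^*a'=0$ and $A+a'$ an instanton. The stabiliser of $A$ is the centre of $G$, which acts trivially on connections. By the slice theorem [DK, §4.2], the map $\kappa\mapsto[A+v(\kappa)]$ parametrises a neighbourhood of $[A]$ in $\mathcal M(E,\phi)$ as a smooth manifold.

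### Proof of (c)

Convergence away from $P$ follows from (12) and the definition of $\tilde A_\lambda$.

The functions $W/\rho$ are bounded in $L^2(Y)$, and $\lambda^2\rho^{-3}\to0$ in $L^2(Y)$. So, by (7) and (12), $F_{A_\lambda}$ differs from $\chi\lambda^2\rho^{-4}\,d\bar y\wedge dy$ by a form that tends to zero in $L^2$. The metric is $g_P+f^2|dy|^2+O(r)$, and the $L^2$-norm of 2-forms on $\mathbb R^4$ is conformally invariant. Substituting $y=\lambda z$ gives, for every continuous function $h$ on $Y$,
$$\int_Yh\,|F_{A_\lambda}|^2\longrightarrow\|F_I\|^2_{L^2(\mathbb R^4)}\int_Ph .$$
In particular the continuous function $[A]\mapsto\sup|F_A|$ is unbounded on $\mathcal M(E,\phi)$. This completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 1

### 7.1 The orbifolds

On $T^7=\mathbb R^7/\mathbb Z^7$ consider the commuting involutions
$$\begin{aligned}
g_1(x)&=(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\
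g_2(x)&=(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\
g_3(x)&=(-x_1,x_2,-x_3,x_4,\tfrac12-x_5,x_6,\tfrac12-x_7),\\
g_3'(x)&=(-x_1,x_2,-x_3,x_4,-x_5,x_6,\tfrac12-x_7),\\
g_4(x)&=x+(\tfrac12,0,0,0,\tfrac12,\tfrac12,0),\\
\sigma(x)&=(-x_1,-x_2,-x_3,x_4,x_5,x_6,x_7).
\end{aligned}$$
The first five preserve $\phi_0$, and $\sigma^*\phi_0=-\phi_0$. Put
$$\Gamma_1=\langle g_1,g_2,g_3\rangle,\qquad\Gamma_2=\langle g_1,g_2,g_3',g_4\rangle .$$
The group $\Gamma_1$ is that of [J2, §12.2]. Our $\phi_0$ is Joyce's after changing the signs of $x_1$ and $x_2$.

An element has a fixed point exactly when it translates none of the coordinates that it does not reverse. The translation $g_4$ has none. For the other non-trivial elements, the table lists the translations of these coordinates, in units of $\frac12$.

| same linear part as | coordinates not reversed | in $\Gamma_1$ | in $\Gamma_2$ |
|---|---|---|---|
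| $g_1$ | 1, 2, 3 | 000 | 000, 100 |
| $g_2$ | 1, 4, 5 | 000 | 000, 101 |
| $g_3$ | 2, 4, 6 | 000 | 000, 001 |
| $g_1g_2$ | 1, 6, 7 | 010 | 010, 100 |
| $g_1g_3$ | 2, 5, 7 | 011 | 001, 011 |
| $g_2g_3$ | 3, 4, 7 | 001 | 001, 001 |
| $g_1g_2g_3$ | 3, 5, 6 | 011 | 001, 010 |

So in either group $\Gamma$, the only non-trivial elements with fixed points are $g_1$, $g_2$, and $g_3$ or $g_3'$. Each fixes sixteen 3-tori. These tori are disjoint, since the pairwise products of the three elements act freely.

Each singular component of $T^7/\Gamma$ is therefore modelled on $(T^3\times\mathbb R^4/\pm1)/H$, with $H$ acting freely on $T^3$. For $\Gamma_1$ there are twelve components, all with $H$ trivial. For $\Gamma_2$, inspecting the action on the fixed tori gives:

* two components from $g_1$, with $H$ trivial;
* four components from $g_2$, with $H=\langle g_1g_4\rangle$;
* four components from $g_3'$, with $H=\langle g_1g_2\rangle$.

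The involution $\sigma$ preserves each fixed torus.

### 7.2 The resolutions

Choose an *axis* tangent to each fixed torus: $\partial_1$ for those of $g_1$ and $g_2$, and $\partial_6$ for those of $g_3$ or $g_3'$. The cross product with the axis is a complex structure $J$ on the normal $\mathbb R^4$. Replace $\mathbb R^4/\pm1$ by the Eguchi–Hanson space $N$ obtained by blowing up with respect to $J$.

An element of $\langle\Gamma,\sigma\rangle$ that preserves the torus sends $J$ to $\pm J$, so it lifts to an isometry of $T^3\times N$. The product $G_2$-form on $T^3\times N$ is parallel and asymptotic to $\phi_0$. The lift therefore multiplies it by the same sign as it multiplies $\phi_0$. We obtain compact manifolds $Y_1$ and $Y_2$, with $\sigma$-equivariant resolution data.

We use Joyce's existence theorem in the following form.

> For such resolution data and all small $t>0$, the resolution carries a torsion-free $G_2$-structure $\phi_t$ with $\sigma^*\phi_t=-\phi_t$. As $t\to0$, $\phi_t$ converges to $\phi_0$ in $C^\infty$ on compact subsets of the smooth part of $T^7/\Gamma$.

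Existence is [J1, II, Theorem 2.2.1]. The estimates giving the convergence are [W1, Proposition 4.20 and Remark 4.26]. For the equivariance see [J1, II, §4.2] and [J2, §12.6]; it holds because Joyce's iteration commutes with diffeomorphisms and with $\phi\mapsto-\phi$. The same facts are used in [Gu, §2.1].

The resolution does not change the fundamental group. By [Ar], $\pi_1(T^7/\Gamma)$ is the quotient of the corresponding crystallographic group by the subgroup generated by elements with fixed points. This subgroup contains lifts of the first three generators. It also contains $\mathbb Z^7$, because each coordinate is reversed by one of those generators. So $Y_1$ is simply connected and $|\pi_1(Y_2)|\le2$. In both cases $b^1=0$, and the holonomy is $G_2$ by [J2, Proposition 10.2.2].

Both groups act effectively on the torus $T^4$ with coordinates $x_4,\dots,x_7$. Choose a small closed ball $\overline{B_R}\subset T^4$ that is disjoint from its images under the non-trivial elements of $\Gamma$. Then $U=T^3\times\overline{B_R}$ embeds in the smooth part of $T^7/\Gamma$, and $\sigma(p,x)=(-p,x)$ on $U$.

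Fix $t$ so small that $\|\phi_t-\phi_0\|_{C^5(U)}<\epsilon$. By Theorem 2, both $(Y_1,\phi_t)$ and $(Y_2,\phi_t)$ have property $(\star)$. This proves part 1 of Theorem 1.

### 7.3 Openness for $Y_2$

We first show that $\sigma^*=-1$ on $H^3(Y_2;\mathbb R)$. The Mayer–Vietoris sequence gives a $\sigma$-equivariant isomorphism
$$H^3(Y_2)\cong H^3(T^7)^{\Gamma_2}\oplus\bigoplus\big(H^1(T^3)\otimes H^2(N)\big)^H,$$
where the sum runs over the ten singular components. An isometry of $N$ acts on $H^2(N)\cong\mathbb R$ by $+1$ if it is $J$-holomorphic, and by $-1$ if it is $J$-antiholomorphic.

* The first summand is spanned by the seven monomials of $\phi_0$, and $\sigma$ negates each of them.
* For the two components from $g_1$, the summand has dimension 3. The map $\sigma$ acts as $-1$ on $T^3$ and trivially on $N$, so it negates the summand.
* For the other eight components, the generator of $H$ fixes the axis $\partial_m$ and reverses the other two directions of $T^3$. It preserves $J$, so the summand is the line $dx_m\otimes H^2(N)$. If $\sigma_*\partial_m=\pm\partial_m$, then $\sigma$ sends $J$ to $\mp J$, because it reverses the cross product. In either case it negates this line.

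Thus $\sigma^*=-1$ on $H^3(Y_2)$, and $b^3(Y_2)=7+6+8=21$.

Let $\phi=\phi_t$. We use Joyce's description of the moduli space [J2, §10.4]. Consider the torsion-free structures $\phi'$ near $\phi$ that satisfy the gauge condition $\pi_7(d^*\phi')=0$, where $\pi_7$ and $d^*$ are defined by $\phi$. They form a smooth family that represents a neighbourhood of $\phi$ in the moduli space. The map $\phi'\mapsto[\phi']$ identifies this family with a neighbourhood of $[\phi]$ in $H^3(Y_2;\mathbb R)$.

The map $\phi'\mapsto-\sigma^*\phi'$ fixes $\phi$ and preserves the gauge condition. By the computation above, it also preserves cohomology classes. Hence $\sigma^*\phi'=-\phi'$ for every $\phi'$ in the family that is close enough to $\phi$. The condition $\|\phi'-\phi_0\|_{C^5(U)}<\epsilon$ is open, so Theorem 2 applies to all these structures. This proves part 2. ∎

## References

[AHS] M. Atiyah, N. Hitchin, I. Singer, *Self-duality in four-dimensional Riemannian geometry*, Proc. Roy. Soc. London A 362 (1978).

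[Ar] M. A. Armstrong, *The fundamental group of the orbit space of a discontinuous group*, Proc. Cambridge Philos. Soc. 64 (1968).

[Br] S. Brendle, *Complex anti-self-dual instantons and Cayley submanifolds*, arXiv:math/0302094.

[DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford University Press, 1990.

[DS] S. Donaldson, E. Segal, *Gauge theory in higher dimensions, II*, arXiv:0902.3239.

[DPW] S. Dwivedi, D. Platt, T. Walpuski, *Associative submanifolds in Joyce's generalised Kummer constructions*, arXiv:2202.00522.

[Gu] D. Gutwein, *A smooth family of $G_2$-instantons over a generalised Kummer construction*, arXiv:2507.00655.

[J1] D. Joyce, *Compact Riemannian 7-manifolds with holonomy $G_2$, I and II*, J. Differential Geom. 43 (1996).

[J2] D. Joyce, *Compact Manifolds with Special Holonomy*, Oxford University Press, 2000.

[MNS] G. Menet, J. Nordström, H. Sá Earp, *Construction of $G_2$-instantons via twisted connected sums*, Math. Res. Lett. 28 (2021).

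[Pl] D. Platt, *$G_2$-instantons on resolutions of $G_2$-orbifolds*, arXiv:2208.10903.

[SW] H. Sá Earp, T. Walpuski, *$G_2$-instantons over twisted connected sums*, Geom. Topol. 19 (2015).

[Ta] C. Taubes, *Self-dual Yang–Mills connections on non-self-dual 4-manifolds*, J. Differential Geom. 17 (1982).

[W1] T. Walpuski, *$G_2$-instantons on generalised Kummer constructions*, Geom. Topol. 17 (2013).

[W2] T. Walpuski, *$G_2$-instantons over twisted connected sums: an example*, arXiv:1505.01080.

[W3] T. Walpuski, *$G_2$-instantons, associative submanifolds, and Fueter sections*, arXiv:1205.5350.

[W4] T. Walpuski, *Spin(7)-instantons, Cayley submanifolds, and Fueter sections*, arXiv:1409.6705.
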